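\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem,empheq,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}^{n-1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\va}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

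\title[Brakke solutions for anisotropic mean curvature flow]{Existence of Brakke solutions for anisotropic \\ mean curvature flow by minimizing movements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct global integral Brakke flows for the mean curvature flow of a smooth, uniformly elliptic norm, in every dimension and from every bounded set of finite perimeter. They are limits of the minimizing movement scheme of Almgren--Taylor--Wang and Luckhaus--Sturzenhecker, and we do not assume that the energies converge. A bound for tubular neighborhoods of the discrete interfaces replaces the monotonicity formula. We also prove that the Luckhaus--Sturzenhecker energy hypothesis holds, along a subsequence, for almost every level set of a regular initial function.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$ and let $E_0\subset\R^n$ be bounded. This paper is about sets $E(t)$ whose boundaries move by anisotropic mean curvature:
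\begin{subequations}\label{Flow}
\begin{empheq}[left=\empheqlbrace]{align}
\quad&\mathrm{V}_\nu=-\psi(\nu)\,\kappa_\phi&&\text{on }\pa E(t),\\
&\kappa_\phi=\dv_{\pa E(t)}D\phi(\nu)&&\text{on }\pa E(t),\\
&E(0)=E_0.
\end{empheq}
\end{subequations}
We use the following notation and assumptions throughout.
\begin{itemize}
\item $\nu$ is the outer unit normal and $\mathrm V_\nu$ is the outer normal velocity.
\item The surface tension $\phi\in C^3(\R^n\setminus\{0\})$ is a norm, and $D^2\phi(\nu)$ is positive definite on $\nu^\perp$ for every $\nu\neq0$.
\item The mobility $\psi$ is an arbitrary norm. The dual norms are $\phi^\circ$ and $\psi^\circ$. We fix $\lambda\geq1$ such that all four norms lie between $\lambda^{-1}|\cdot|$ and $\lambda|\cdot|$. Constants $c,C>0$ depend only on $n,\phi,\psi$.
\item A set $E$ of finite perimeter is identified with its points of density one. Then $\pa E=\spt|D\chi_E|$. With $\pa^*E$ the reduced boundary, we put
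\[
\mu_E:=\phi(\nu_E)\,\HH\res\pa^*E,\qquad P_\phi(E):=\mu_E(\R^n).
\]
\item $\rho_E(x):=\inf_{y\in\pa E}\psi^\circ(x-y)$. The signed distance $d_E$ equals $-\rho_E$ in $E$ and $\rho_E$ outside $E$. Balls $B_r(x)$, the distance $\dist$, and the open $r$-neighborhood $U^r$ of a set $U$ are Euclidean.
\end{itemize}

\subsection{Background and problem setting}

The law \eqref{Flow} is a gradient flow of $P_\phi$. Its smooth solutions develop singularities. The level set method \cite{CGG91} continues them, but does not by itself provide a curvature or an energy balance. Both are part of Brakke's notion of solution \cite{Bra78}. For the Euclidean norm, Brakke flows were constructed in \cite{Bra78,Ilm93,Ilm94,KT17,ST24}. These constructions obtain rectifiability from a monotonicity formula, either directly or through Allard's compactness theorem. Such a formula essentially characterizes the area functional \cite{All74}. For other norms, rectifiability is known once a positive density is assumed \cite{DDG18,ADHR19}. To our knowledge, the existence of integral Brakke flows for \eqref{Flow} in general dimension has remained open.

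The natural approximation of \eqref{Flow} is the minimizing movement scheme of Almgren--Taylor--Wang \cite{ATW93} and Luckhaus--Sturzenhecker \cite{LS95}. For $h>0$, one starts from $E_0$ and chooses
\begin{equation}\label{Scheme}
E_{k+1}\in\operatorname*{argmin}_F\Big\{P_\phi(F)+\frac1h\int_Fd_{E_k}\ud x\Big\},\qquad E^h(t):=E_k\ \text{ for }kh\leq t<(k+1)h.
\end{equation}
The empty set is its own successor. Limits of $E^h$ as $h\to0$ are called flat flows. They are consistent with the level set flow \cite{Cha04,CMP17,CMNP19}. Luckhaus and Sturzenhecker showed that an isotropic flat flow is a distributional solution \emph{provided that}
\begin{equation}\label{LS}
\int_0^TP_\phi(E^h(t))\ud t\to\int_0^TP_\phi(E(t))\ud t.
\end{equation}
The same hypothesis is used for anisotropic energies in \cite{CDM24}. Its analogs are assumed for the anisotropic Allen--Cahn equation in \cite{LSU25}, and in the derivation of Brakke's inequality from thresholding in \cite{LO20}. It has been verified for outward minimizing sets \cite{DL20,CN22}. Hensel and Laux \cite{HL25} avoid such hypotheses in the isotropic case by a solution concept that requires neither integrality nor a local energy inequality.

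We show that flat flows give integral Brakke flows without \eqref{LS}, and that \eqref{LS} holds for generic data. We are not aware of either statement about \eqref{Scheme} in the literature, even for the Euclidean norm. For that norm, Evans and Spruck \cite{ES95} proved that almost every level set of the viscosity solution is a unit density Brakke flow, and Ullrich and Laux \cite{UL24} proved that it is a distributional solution. Those results use a different approximation.

\subsection{Weak solutions}

A varifold $V$ is a Radon measure on $\R^n\times(\mathbb S^{n-1}/\{\pm1\})$, with projection $\|V\|$ onto $\R^n$. It is integral if it is induced by an $(n-1)$-rectifiable set with integer multiplicity. We then write $\nu$ for a unit normal of that set. All our expressions are even in $\nu$. The anisotropic first variation is
\[
\delta_\phi V(X):=\int\bT(\nu):DX\ud V,\qquad\bT(\nu):=\phi(\nu)\mathbf I-\nu\otimes D\phi(\nu),\qquad(DX)_{ij}=\pa_jX_i.
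\]

\begin{defn}[Weak solution]\label{Def}
Sets $E(t)$ of finite perimeter and Radon measures $\mu_t$, defined for $t\geq0$ and supported in a fixed ball, form a weak solution of \eqref{Flow} if the following hold.
\begin{enumerate}[label=(\arabic*)]
\item The map $t\mapsto\chi_{E(t)}$ is continuous in $L^1$, $E(0)=E_0$, $\mu_0=\mu_{E_0}$, and $\mu_{E(t)}\leq\mu_t$ for every $t$.
\item For a.e.\ $t$, there are an integral varifold $V_t$ and a vector field $H(\cdot,t)$ parallel to $\nu$ such that
\[
\mu_t=\phi(\nu)\|V_t\|,\qquad\delta_\phi V_t(X)=-\int H\cdot X\ud\|V_t\|\quad\text{for }X\in C_c^1(\R^n,\R^n).
\]
Moreover, $\int_0^\infty\int|H|^2\ud\|V_t\|\ud t<\infty$.
\item For all $0\leq t_1<t_2$ and $0\leq\eta\in C_c^1(\R^n\times[0,\infty))$, Brakke's inequality holds:
\begin{equation}\label{Brakke}
\mu_t(\eta(\cdot,t))\Big|_{t_1}^{t_2}\leq\int_{t_1}^{t_2}\!\!\int\Big\{\psi(\nu)\big(-\eta|H|^2+(H\cdot\nu)D\phi(\nu)\cdot\na\eta\big)+\phi(\nu)\pa_t\eta\Big\}\ud\|V_t\|\ud t.
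\end{equation}
\item In the sense of distributions on $\R^n\times(0,\infty)$,
\begin{equation}\label{Transport}
\pa_t\chi_E=\psi(\nu_{E(t)})(H\cdot\nu_{E(t)})\,(\HH\res\pa^*E(t))\otimes\mathrm dt.
\end{equation}
\end{enumerate}
The solution has \emph{unit density} if $\mu_t=\mu_{E(t)}$ for a.e.\ $t$.
\end{defn}

\begin{rem}
A smooth solution satisfies \eqref{Brakke} with equality and with $H=-\kappa_\phi\nu$. For $\phi=\psi=|\cdot|$, conditions (2) and (3) define an integral Brakke flow. As in \cite{ST24}, condition (4) excludes the trivial Brakke flow that vanishes at once. For a unit density solution, (2) and (4) are the distributional formulation of \cite{LS95}.
\end{rem}

\subsection{Main results}

The first theorem concerns arbitrary initial sets.

\begin{thm}[Existence of weak solutions, I]\label{ThmI}
Every bounded set $E_0\subset\R^n$ of finite perimeter is the initial datum of a weak solution of \eqref{Flow} such that $\HH(\spt\mu_t)<\infty$ for a.e.\ $t$.

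If $|\pa E_0|=0$, then for any sequence $h\to0$ and any choice of minimizers in \eqref{Scheme}, there are a subsequence and such a weak solution with
\[
\chi_{E^h(t)}\to\chi_{E(t)}\ \text{ in }L^1,\qquad\mu_{E^h(t)}\overset{*}{\rightharpoonup}\mu_t\qquad\text{for every }t\geq0.
\]
\end{thm}

The second theorem concerns generic initial sets. Call a Lipschitz function $u_0:\R^n\to[a_-,a_+]$ \emph{admissible} if it equals $a_+$ outside a ball and there is a vector field $z\in L^\infty(\R^n,\R^n)$ such that
\begin{equation}\label{Admissible}
\phi^\circ(z)\leq1\ \text{ and }\ z\cdot\na u_0=\phi(\na u_0)\ \text{ a.e.},\qquad\dv z\text{ is a finite measure}.
\end{equation}

\begin{thm}[Existence of weak solutions, II]\label{ThmII}
Let $u_0$ be admissible, and let $E^{a,h}$ be any solutions of \eqref{Scheme} starting from $\{u_0<a\}$. Every sequence $h\to0$ has a subsequence along which the following holds for a.e.\ $a\in(a_-,a_+)$. The sets $E^{a,h}(t)$ converge in $L^1$ to a set $E^a(t)$ for every $t$, and
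\[
\int_0^T\big|P_\phi(E^{a,h}(t))-P_\phi(E^a(t))\big|\ud t\to0\qquad\text{for every }T>0.
\]
The sets $E^a(t)$ are those of a unit density weak solution of \eqref{Flow}.
\end{thm}

\begin{rem}
The truncation of a function $f$ to $[a_-,a_+]$ is admissible in each of the following cases.
\begin{itemize}
\item $f\in C^2$, the set $\{f\leq a_+\}$ is compact, and $\na f\neq0$ on $\{a_-\leq f\leq a_+\}$.
\item $f=\dist(\cdot,K)$ for a nonempty compact set $K$, and $a_->0$.
\end{itemize}
In both cases, $z$ is $D\phi(\na f)$ times a cut-off function. In the second case, $|\na f|=1$ and $\na f\in BV_{\rm loc}(\R^n\setminus K)$ by semiconcavity. Thus Theorem \ref{ThmII} applies to almost every parallel set of an arbitrary compact set.
\end{rem}

\begin{rem}
We do not prove unit density for every initial set, which is a form of the multiplicity one problem. Crystalline surface tensions are not covered.
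\end{rem}

\subsection{Difficulties, strategies, and novelty}

A related scheme appears in the work of Wang, Wang, and Zhang \cite{WWZ25} on two-phase harmonic map flows, where the Chen--Struwe approximation is not available. They use a minimizing movement that keeps the constraint exactly. They compare each minimizer with a transported copy of its predecessor, and they pass to the limit in an Euler--Lagrange equation of divergence form. Their interface is a given smooth mean curvature flow. We use a minimizing movement for the interface itself, where the constraint to be kept is integrality.

\subsubsection{A toy model: tubes around a smooth flow}

The following computation is only motivation and is not used in the proofs. Let $E(t)$ be a smooth solution and let $\rho=\rho_{E(t)}$. Away from the interface, $\rho$ is a supersolution of a parabolic equation \cite{Son93,CMP17}. Including the jump of $D\phi(\na\rho)$ across the interface, we get
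\[
\pa_t\rho-\dv D\phi(\na\rho)\geq-2\mu_{E(t)}.
\]
For $s>0$, let
\begin{equation}\label{Defq}
q_s(r):=\tfrac12(s-r)_+^2,\qquad r\in\R.
\end{equation}
Multiplication by $(s-\rho)_+$ gives
\[
\frac{\mathrm d}{\mathrm dt}\int q_s(\rho)\ud x+\int_{\{\rho<s\}}\phi(\na\rho)\ud x\leq2sP_\phi(E(t)).
\]
Since $\psi(\na\rho)=1$, the tube $\{\rho<s\}$ has volume $O(s)$ on average in time. Such a bound survives weak limits, and it confines the limit measure to a set of finite $\HH$ measure.

\subsubsection{The scheme vs.\ the toy model: difficulties and adaptations}

The first difficulty is to prove the tube estimate for the scheme, down to the scale $\sqrt h$. This is Proposition \ref{Tube}. It uses the one-parameter family of minimum problems introduced by Chambolle \cite{Cha04}, and the comparison with the distance function used in \cite{CMP17}. The estimate supplies the density hypothesis of the rectifiability theorem in \cite{ADHR19}.

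The second difficulty is that minimality gives only a global energy inequality, with half of the dissipation. In Proposition \ref{Sharp}, we transport the old interface onto the new one where both are flat, and leave it in place elsewhere. Convexity gives the exact terms of \eqref{Brakke} on the flat part, and minimality controls the rest. The rest is negligible because the limit is already known to be rectifiable. Flatness at small scales was also used in \cite{LS95}. Our argument needs no classification of entire minimizers, and hence no restriction on the dimension.

The third difficulty is to exclude hidden boundaries for generic data. Evans and Spruck \cite{ES95} do this for their approximation through an $L^1$ bound on the curvature of the level sets. Lemma \ref{Stable} shows that the scheme preserves a dual form of that bound.

\section{Functional problems}

Fix $h>0$ and put $\ell:=\sqrt h$. Let $g:\R^n\to\R$ be $1$-Lipschitz with respect to $\psi^\circ$, with $g(x)\to+\infty$ as $|x|\to\infty$. For sets of finite measure, consider
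\[
J_g(F):=P_\phi(F)+h^{-1}\int_Fg\ud x.
\]
A minimizer of some such $J_g$ is called \emph{$h$-minimal}. The next proposition collects known facts \cite{ATW93,LS95,Cha04}.

\begin{prop}\label{Basic}
The functional $J_g$ has a minimizer. There is $C_0=C_0(n,\phi,\psi)\geq1$ such that every minimizer $F$ has the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item $g\leq C_0\ell$ on $F$, and $g\geq-C_0\ell$ on $\R^n\setminus F$. In particular, $|g|\leq C_0\ell$ on $\pa F$.
\item If $B$ is a ball of radius $\ell$ and $F\sd G\Subset B$, then
\begin{equation}\label{Almost}
\mu_F(B)\leq\mu_G(B)+C\ell^{-1}|F\sd G|.
\end{equation}
For $x\in\pa F$ and $0<r\leq\ell$,
\begin{equation}\label{Density}
cr^{n-1}\leq\mu_F(B_r(x))\leq Cr^{n-1},\qquad\min\{|B_r(x)\cap F|,|B_r(x)\setminus F|\}\geq cr^n.
\end{equation}
\item For $X\in C_c^1(\R^n,\R^n)$, $\int_{\pa^*F}\bT(\nu_F):DX\ud\HH=-h^{-1}\int_{\pa^*F}g\,\nu_F\cdot X\ud\HH$.
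\item If $\tilde F$ minimizes $J_{\tilde g}$ and $g>\tilde g$ everywhere, then $F\subset\tilde F$.
\end{enumerate}
\end{prop}

\begin{proof}
Existence follows by the direct method. For (a), let $x\in F$ with $g(x)=2\lambda r>0$, so that $g\geq r$ on $B_r(x)$. Put $m(t)=|F\cap B_t(x)|>0$. Comparison with $F\setminus B_t(x)$ gives
\[
\mu_F(B_t(x))+h^{-1}r\,m(t)\leq\lambda m'(t)\qquad\text{for a.e. }t<r.
\]
By the isoperimetric inequality, $m^{1-1/n}\leq Cm'$, so $m(t)\geq ct^n$. Integration over $(r/2,r)$ now gives $h^{-1}r^{n+2}\leq Cr^n$, that is, $r\leq C\ell$. For the complement, compare with $F\cup B_t(x)$.

If $B$ misses $\pa F$, then \eqref{Almost} is trivial. Otherwise $|g|\leq C\ell$ on $B$, and \eqref{Almost} follows from minimality. The estimates \eqref{Density} are the standard consequences of \eqref{Almost}; see \cite[Section 2]{DM15}. Variation along the flow of $X$ gives (c). For (d), add $J_g(F)\leq J_g(F\cap\tilde F)$ and $J_{\tilde g}(\tilde F)\leq J_{\tilde g}(F\cup\tilde F)$. Since $P_\phi$ is submodular, we obtain $\int_{F\setminus\tilde F}(g-\tilde g)\leq0$.
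\end{proof}

We also use the compactness and regularity theory of almost minimizers \cite{Bom82,DS02,DM15}, in the following form.
\begin{enumerate}[label=(R)]
\item Sets satisfying \eqref{Almost} with $\ell=1$ and a fixed constant are precompact in $L^1_{\rm loc}$. A limit again satisfies \eqref{Almost}, and the boundaries converge locally in the Hausdorff distance. If the limit agrees with a half-space in an open set, then on compact subsets of it the boundaries are eventually $C^1$ graphs that converge in $C^1$ to the hyperplane.
\end{enumerate}

For the rest of this section, $E$ is a nonempty bounded set of finite perimeter, and $E^+$ minimizes $J_d$ with $d=d_E$. We write
\[
\rho:=\rho_E,\qquad\rho^+:=\rho_{E^+},\qquad S:=E\sd E^+,\qquad\cD:=\frac1h\int_S\rho\ud x,\qquad v:=\frac dh\ \text{ on }\pa E^+.
\]
By Proposition \ref{Basic}(a), $\rho\leq C_0\ell$ on $S\cup\pa E^+$. Since $\int_Fd-\int_Ed=\int_{F\sd E}\rho$, minimality gives
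\begin{gather}
P_\phi(E^+)+\cD\leq P_\phi(E),\label{Energy}\\
P_\phi(E^+)\leq P_\phi(F)\qquad\text{whenever }F\sd E^+\subset S.\label{Between}
\end{gather}
Here and below, inclusions involving $S$ are meant up to null sets.

\begin{lem}\label{Estimates}
\begin{enumerate}[label=\rm(\alph*)]
\item $h\int_{\pa^*E^+}v^2\ud\HH\leq C\cD$.
\item Let $E$ be $h$-minimal and let $U$ be a Borel set. For $0<\tau\leq12C_0\ell$ and $0<M\leq\ell^{-1}$,
\begin{align}
|U\cap\{\rho<\tau\}|&\leq C\tau\,\mu_E(U^{2\lambda\tau}),\label{Thin}\\
|U\cap S|&\leq CMh\,\mu_E(U^{2\lambda\ell})+M^{-1}\cD.\label{Volume}
\end{align}
\item If $F$ has finite perimeter, $F\sd E^+\subset S$, and $0\leq\eta\in C_c^1(\R^n)$, then
\begin{equation}\label{Crude}
\mu_{E^+}(\eta)\leq\mu_F(\eta)+\lambda\int_{F\sd E^+}|\na\eta|\ud x.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Parts (a) and (b) follow \cite{LS95}. Let $x\in\pa E^+$ with $\rho(x)>0$, and let $B$ be the ball about $x$ of radius $r=\rho(x)/(2\lambda C_0)\leq\ell$. On $B$ we have $|d-d(x)|\leq\rho(x)/2$. Thus $S\cap B$ is either $B\cap E^+$ or $B\setminus E^+$. By \eqref{Density},
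\[
\int_{B\cap\pa^*E^+}\rho^2\ud\HH\leq Cr^{n+1}\leq C\int_{B\cap S}\rho\ud x.
\]
The Besicovitch covering theorem gives (a).

If $\rho(x)<\tau$, then $B_{2\lambda\tau}(x)$ contains a ball of radius $\tau$ centered on $\pa E$. Hence $\mu_E(B_{2\lambda\tau}(x))\geq c\tau^{n-1}$. Integration over $x\in U\cap\{\rho<\tau\}$ proves \eqref{Thin}. Splitting $S$ at the level $\rho=Mh$ proves \eqref{Volume}.

For (c), let $U_a=\{\eta>a\}$ and apply \eqref{Between} to $(F\cap U_a)\cup(E^+\setminus U_a)$. For a.e.\ $a>0$, the formula for the perimeter of this set \cite[Chapter 16]{Mag12} gives
\[
\mu_{E^+}(U_a)\leq\mu_F(U_a)+\lambda\HH\big(\{\eta=a\}\cap(F\sd E^+)\big).
\]
Integrate in $a$ and use the coarea formula.
\end{proof}

We now prove the discrete version of the toy model.

\begin{prop}[Tube inequality]\label{Tube}
Let $E$ be $h$-minimal, let $s\geq12C_0\ell$, and let $q_s$ be as in \eqref{Defq}. Then
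\begin{equation}\label{TubeIneq}
h\,|\{\rho<s\}|\leq C\Big(3sh\,P_\phi(E)+\int q_s(\rho)\ud x-\int q_s(\rho^+)\ud x\Big).
\end{equation}
If $E^+$ is empty, then $\rho^+=\infty$ and $q_s(\rho^+)=0$.
\end{prop}

\begin{proof}
\emph{Step 1. A family of minimizers.} For $a\in\R$, choose a minimizer $F_a$ of $J_{d-a}$, with $F_0=E^+$. These sets increase with $a$ by Proposition \ref{Basic}(d). Put
\[
w(x):=\inf\{a:x\in F_a\},\qquad p(a):=P_\phi(F_a).
\]
Then $\{w<a\}\subset F_a\subset\{w\leq a\}$, and $|w-d|\leq C_0\ell$ by Proposition \ref{Basic}(a). We claim that
\begin{equation}\label{wrho}
|w|\leq\rho^+.
\end{equation}
Let $\psi^\circ(\xi)<a$. The set $E^++\xi$ minimizes $J_{d(\cdot-\xi)}$, and $d-a<d(\cdot-\xi)<d+a$. Hence
\[
F_{-a}\subset E^++\xi\subset F_a.
\]
Now let $a>\rho^+(x)$. We can choose such a $\xi$ with $x-\xi\in E^+$, and another one with $x-\xi\notin E^+$. Thus $x\in F_a\setminus F_{-a}$, which proves \eqref{wrho}.

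\emph{Step 2. An upper bound for $\int p$.} The function $m(a):=\min J_{d-a}$ is concave, and $-h^{-1}|F_a|$ is a supergradient at $a$. Therefore $m(b)-m(a)=-h^{-1}\int_a^b|F_t|\ud t$ for $a<b$. We also have
\[
b|F_b|-a|F_a|-\int_a^b|F_t|\ud t=\int_{F_b\setminus F_a}w\ud x.
\]
The two identities give
\[
h\big(p(b)-p(a)\big)=\int_{F_b\setminus F_a}(w-d)\ud x.
\]
Take one level equal to $0$ and integrate over the other. With $\sigma:=1-2\chi_{E^+}$, so that $\sigma w=|w|$, we find
\[
h\int_{-s}^s\big(p(a)-p(0)\big)\ud a=\int(s-|w|)_+\,(|w|-\sigma d)\ud x\leq\int\big(q_s(\sigma d)-q_s(|w|)\big)\ud x.
\]
The inequality is the convexity of $q_s$. By \eqref{wrho}, $q_s(|w|)\geq q_s(\rho^+)$. Outside $S$ we have $\sigma d=\rho$. On $S$ we have $\sigma d=-\rho$ and $\rho\leq s$, so $q_s(\sigma d)=q_s(\rho)+2s\rho$. Using \eqref{Energy}, we conclude that
\begin{equation}\label{Upperp}
h\int_{-s}^sp(a)\ud a\leq2sh\,P_\phi(E)+\int q_s(\rho)\ud x-\int q_s(\rho^+)\ud x.
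\end{equation}

\emph{Step 3. A lower bound for $\int p$.} Put $r=12C_0\ell$ and let $r\leq\rho(x)<s$. On a segment from $x$ to a $\psi^\circ$-nearest point of $\pa E$, take $x'$ with $\psi^\circ(x-x')=r$. Then $|d(x)-d(x')|=r$, and both values lie in $(-s,s)$. On the $\psi^\circ$-balls of radius $r/4$ about $x$ and $x'$, the function $w$ differs from $d(x)$ and $d(x')$, respectively, by at most $r/4+C_0\ell=r/3$.

Let $a$ lie in the open middle third of the interval between $d(x)$ and $d(x')$. Then $F_a$ contains one of these balls and misses the other. The relative isoperimetric inequality gives
\[
\int_{-s}^s\mu_{F_a}(B_{2\lambda r}(x))\ud a\geq cr^n.
\]
Integrating in $x$, we obtain $|\{r\leq\rho<s\}|\leq C\int_{-s}^sp(a)\ud a$. By \eqref{Thin}, $|\{\rho<r\}|\leq CsP_\phi(E)$. Together with \eqref{Upperp}, these bounds prove \eqref{TubeIneq}.
\end{proof}

We turn to the local energy inequality. Let $r_0=c_1\ell$, where $c_1\in(0,\frac14)$ is fixed in the next lemma. Let $e$ be a unit vector. A point $x\in\pa E\cup\pa E^+$ is \emph{$(\delta,e)$-regular} if, for one choice of $\hat e=\pm e$, the sets $E$ and $E^+$ are subgraphs $\{t<f(y)\}$ and $\{t<f^+(y)\}$ in the cylinder
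\[
Z(x):=\{x+y+t\hat e:\ y\perp e,\ |y|<r_0,\ |t|<r_0\},
\]
where $f,f^+\in C^1$ satisfy $|f|,|f^+|\leq\delta r_0$ and $|\na f|,|\na f^+|\leq\delta$.

\begin{lem}\label{Flat}
There is $c_1=c_1(n,\phi,\psi)$ such that for each $\delta\in(0,1)$ there is $\va_\delta>0$ with the following property. If $E$ is $h$-minimal, $x\in\pa E\cup\pa E^+$, and
\[
\sum_{G=E,E^+}\int_{B_\ell(x)\cap\pa^*G}\big(1-(\nu_G\cdot e)^2\big)\ud\HH+\ell^{-1}|S\cap B_\ell(x)|\leq\va_\delta\ell^{n-1},
\]
then $x$ is $(\delta,e)$-regular.
\end{lem}

\begin{proof}
Rescale to $\ell=1$ and $x=0$. Consider a sequence of such configurations for which the left side tends to zero and the directions converge to $e$. By (R), along a subsequence both sets converge in $L^1(B_1)$ to the same almost minimizer $G$, and $0\in\pa G$. The derivatives of $\chi_G$ in directions orthogonal to $e$ vanish in $B_1$. Hence $\pa G\cap B_1$ consists of a locally finite family of hy\-per\-planes orthogonal to $e$.

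Suppose that two consecutive hyperplanes meet $B_{1/4}$ and are at distance $\gamma$. Switch the phase between them over a disc of radius $\frac12$. This lowers $P_\phi$ by at least $c-C\gamma$ and changes a volume at most $C\gamma$. Thus $\gamma\geq c$ by \eqref{Almost}. For a small enough $c_1$, the set $G$ is therefore a half-space in $B_{4c_1}$. By (R), the origin is eventually $(\delta,e)$-regular. The lemma follows by contradiction.
\end{proof}

\begin{prop}[Local energy inequality]\label{Sharp}
There is $\delta_0>0$ such that for each $\delta\in(0,\delta_0]$ there is $C_\delta$ with the following property. Let $E$ be $h$-minimal and $\ell\leq\delta$. Let $e(x)$ be a unit vector field that is constant on each cube of a grid, and let $Y$ be the union of the faces of the grid. Put
\begin{equation}\label{Defb}
b:=\sum_{G=E,E^+}\int_{\pa^*G}\big(1-(\nu_G\cdot e)^2+\chi_{Y^{2\ell}}\big)\ud\HH+\ell^{-1}|S|.
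\end{equation}
Then there is a Lipschitz function $\zeta:\R^n\to[0,1]$ with $\HH(\pa^*E^+\cap\{\zeta<1\})\leq C_\delta b$ such that, for all $0\leq\eta\in C_c^2(\R^n)$,
\begin{equation}\label{SharpIneq}
\begin{aligned}
\mu_{E^+}(\eta)-\mu_E(\eta)\leq{}&h\int_{\pa^*E^+}\zeta\,\psi(\nu)\big(-\eta v^2+v\,D\phi(\nu)\cdot\na\eta\big)\ud\HH\\
&+\|\eta\|_{C^2}\Big(C\delta\big(hP_\phi(E)+\cD\big)+C_\delta hb\Big).
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. The cut-off.} Let $\cB$ be the set of points $x\in\pa E\cup\pa E^+$ that lie in $Y^\ell$ or are not $(\delta,e(x))$-regular. Choose a maximal family $x_1,\dots,x_N\in\cB$ with mutual distances at least $2\ell$. The balls $B_\ell(x_i)$ are disjoint. By \eqref{Density} and Lemma \ref{Flat}, each contributes at least $\min\{c,\va_\delta\}\ell^{n-1}$ to $b$. Hence $N\ell^{n-1}\leq C_\delta b$. Put $U:=\cB^{3\ell/\delta}$. The set $U^{2\lambda\ell}$ is covered by $C_\delta N$ balls of radius $\ell$, so
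\begin{equation}\label{BadArea}
(\mu_E+\mu_{E^+})(U^{2\lambda\ell})\leq C_\delta b.
\end{equation}
Define
\[
\zeta:=\sin^2\beta,\qquad\beta:=\tfrac\pi2\min\big\{1,\big(\delta\ell^{-1}\dist(\cdot,\cB)-1\big)_+\big\},
\]
with $\zeta=1$ if $\cB$ is empty. Then $\zeta=0$ on $\cB^{\ell/\delta}$, $\zeta=1$ outside $\cB^{2\ell/\delta}$, and $|\na\beta|\leq2\delta/\ell$. The bound on $\{\zeta<1\}$ follows from \eqref{BadArea}.

\emph{Step 2. An intermediate set.} The set $\Gamma:=\pa E^+\setminus\overline\cB$ is a $C^1$ hypersurface. For $x\in\Gamma$, the cylinder $Z(x)$ lies in a single cube. The direction $\hat e$ is determined by $\hat e\cdot\nu_{E^+}>0$, so it is locally constant on $\Gamma$. Let $\omega(x)$ be the unique number with $|\omega(x)|\leq\delta r_0$ and $x-\omega(x)\hat e\in\pa E$. In a cylinder, $\omega=f^+-f$.

Let $K\subset S$ be the union, over $x\in\Gamma$, of the segments from $x-\omega\hat e$ to $x-(1-\zeta(x))\omega\hat e$. Put $F:=E\sd K$.

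Fix $x\in\Gamma\cap\spt\zeta$. A segment that meets the concentric half of $Z(x)$ has its base point in $Z(x)$, and hence on the graph of $f^+$. In this half cylinder, $F$ is therefore the subgraph of the Lipschitz function $f+\zeta\omega$. Here and in Step 4, $\zeta$ and $\beta$ are evaluated on $\Gamma$ and regarded as functions of $y$. The closure of $K$ is covered by these half cylinders, apart from degenerate segments, and $F=E$ elsewhere. The same observation shows that the maps $x\mapsto x-\omega\hat e$ and $x\mapsto x-(1-\zeta)\omega\hat e$ are injective on $\Gamma\cap\spt\zeta$.

\emph{Step 3. From $F$ to $E^+$.} We have $F\sd E^+=S\setminus K$. Let $x\in S\setminus U$ with $\rho(x)<r_0/(4\lambda)$. A nearest point of $\pa E$ is regular, and $x$ lies between the two graphs in its cylinder. The point of $\pa E^+$ on the vertical line through $x$ is outside $\cB^{2\ell/\delta}$. So $\zeta=1$ there, and $x\in K$. Hence
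\[
S\setminus K\subset(S\cap U)\cup\big(S\cap\{\rho\geq r_0/(4\lambda)\}\big).
\]
The last set has measure at most $C\ell\cD$. Apply \eqref{Volume} with $M=\delta^{-1}$, then \eqref{BadArea} and \eqref{Crude}. We obtain
\begin{equation}\label{FtoE+}
\mu_{E^+}(\eta)-\mu_F(\eta)\leq\|\eta\|_{C^1}\big(C\delta\cD+C_\delta hb\big).
\end{equation}

\emph{Step 4. From $E$ to $F$.} For $p\perp e$, let $\Psi(p):=\phi(\hat e-p)$. This function is convex and $C^2$. On $\Gamma$, write $\mathrm dy=(\nu\cdot\hat e)\,\mathrm d\HH$. Let $\eta_E,\eta_F,\eta_+$ be the values of $\eta$ at heights $f$, $f+\zeta\omega$, $f^+$. By Step 2,
\[
\mu_F(\eta)-\mu_E(\eta)=\int_\Gamma\big\{\eta_F\Psi(\na f+\na(\zeta\omega))-\eta_E\Psi(\na f)\big\}\ud y.
\]
We may assume $\|\eta\|_{C^2}\leq1$. All slopes are $O(\delta)$, and $|\omega|\leq\delta$. So the integrand equals
\begin{equation}\label{Split}
\eta_+\big\{\Psi(\na f+\na(\zeta\omega))-\Psi(\na f)\big\}+\phi(e)\,\zeta\omega\,\pa_{\hat e}\eta+O(\delta|\omega|).
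\end{equation}
Note that $\na f+\na(\zeta\omega)=\na f^+-\na((1-\zeta)\omega)$. By convexity,
\begin{align*}
\Psi(\na f+\na(\zeta\omega))-\Psi(\na f)&\leq D\Psi(\na f+\na(\zeta\omega))\cdot\na(\zeta\omega)\\
&=D\Psi(\na f^+)\cdot\na(\zeta\omega)-A\na((1-\zeta)\omega)\cdot\na(\zeta\omega),
\end{align*}
where the symmetric matrix $A$ is an average of $D^2\Psi$, so $0\leq A\leq C\mathbf I$. Put $|p|_A^2=Ap\cdot p$. As in the IMS localization formula of spectral theory,
\[
-A\na(\omega\cos^2\beta)\cdot\na(\omega\sin^2\beta)=\omega^2|\na\beta|_A^2-\big|\sin\beta\cos\beta\,\na\omega+\omega\cos2\beta\,\na\beta\big|_A^2\leq\frac{C\delta^2\omega^2}h.
\]

The Euler--Lagrange equation of $E^+$ on $\Gamma$ reads
\[
\int_\Gamma D\Psi(\na f^+)\cdot\na g\ud y=-\int_\Gamma vg\ud y
\]
for Lipschitz functions $g$ with compact support in $\Gamma$. The choice $g=\eta_+\zeta\omega$ gives
\[
\int_\Gamma\eta_+D\Psi(\na f^+)\cdot\na(\zeta\omega)\ud y=-\int_\Gamma\zeta\omega\big(\eta_+v+D\Psi(\na f^+)\cdot\na_y\eta_+\big)\ud y.
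\]
The vector $-D\Psi(0)$ is the component of $D\phi(\hat e)$ in $e^\perp$, and $D\phi(\hat e)\cdot\hat e=\phi(e)$. Therefore
\[
-D\Psi(\na f^+)\cdot\na_y\eta_++\phi(e)\pa_{\hat e}\eta=D\phi(\nu)\cdot\na\eta+O(\delta).
\]
Inserting these relations into \eqref{Split}, we get
\begin{equation}\label{EtoF}
\mu_F(\eta)-\mu_E(\eta)\leq\int_\Gamma\zeta\omega\big(-\eta v+D\phi(\nu)\cdot\na\eta\big)\ud y+C\int_\Gamma\Big(\delta|\omega|+\frac{\delta^2\omega^2}h\Big)\ud y.
\end{equation}

It remains to relate $\omega$ to $v$. A point $x\in\Gamma$ lies at height $\omega(x)$ above the $\delta$-Lipschitz graph of $f$. For small $\delta_0$, its $\psi^\circ$-nearest points on $\pa E$ lie in $Z(x)$. Since $\max\{\xi\cdot\hat e:\psi^\circ(\xi)\leq1\}=\psi(e)$, it follows that
\[
\omega=\big(\psi(e)+O(\delta)\big)\,d=\big(1+O(\delta)\big)\,h\,\psi(\nu)\,v\qquad\text{on }\Gamma.
\]
Also $\mathrm dy=(1+O(\delta))\,\mathrm d\HH$. Thus the right side of \eqref{EtoF} differs from the first term on the right of \eqref{SharpIneq} by at most $C\delta h\int_{\pa^*E^+}(1+v^2)\ud\HH$. By \eqref{Energy} and Lemma \ref{Estimates}(a), this is at most $C\delta(hP_\phi(E)+\cD)$. Adding \eqref{FtoE+} completes the proof.
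\end{proof}

\section{Constructions of weak solutions}

\subsection{The general case: proof of Theorem \ref{ThmI}}

\subsubsection{Construction of approximating solutions}

Along a sequence $h\to0$, we run \eqref{Scheme} from sets $E_0^h$ contained in a fixed ball $B_{R_0}$ such that
\begin{equation}\label{Initial}
|E_0^h\sd E_0|\to0,\qquad P_\phi(E_0^h)\to P_\phi(E_0),\qquad\big|\{\rho_{E_0^h}\leq C_0\sqrt h\}\big|\to0.
\end{equation}
If $|\pa E_0|=0$, we take $E_0^h=E_0$ and the given sequence $h$. Otherwise, we take smooth sets that converge to $E_0$ in volume and perimeter. They satisfy the second condition by Reshetnyak's continuity theorem. For each of them, we choose $h$ small enough to obtain the third condition.

Let $S_k,\cD_k,v_k$ refer to the step from $E_k$ to $E_{k+1}$, and put $P_0:=\sup_hP_\phi(E_0^h)$. Intersection with a convex set does not increase $P_\phi$, so every $E_k$ lies in $\overline B_{R_0}$. Steps with $E_k=\emptyset$ contribute nothing to the estimates below.

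Write $\mu_t^h:=\mu_{E^h(t)}$, and let $V_t^h$ be the varifold of $\pa^*E^h(t)$. Put $H^h:=v_k\nu_{E_{k+1}}$ while $E^h(t)=E_{k+1}$, and $H^h:=0$ for $t<h$. By Proposition \ref{Basic}(c),
\begin{equation}\label{DiscreteEL}
\delta_\phi V_t^h(X)=-\int H^h\cdot X\ud\|V_t^h\|\qquad\text{for }t\geq h.
\end{equation}

\subsubsection{Uniform estimates and convergence of $E^h$ and $\mu^h$}

By \eqref{Energy} and Lemma \ref{Estimates}(a),
\begin{equation}\label{Uniform}
\sup_kP_\phi(E_k)\leq P_0,\qquad\sum_k\cD_k\leq P_0,\qquad\int_0^\infty\!\!\int|H^h|^2\ud\|V_t^h\|\ud t\leq CP_0.
\end{equation}
For $1\leq i<j$, sum \eqref{Volume} with $U=\R^n$ and $M=((j-i)h)^{-1/2}$. This gives
\begin{equation}\label{Holder}
\sum_{k=i}^{j-1}|S_k|\leq CP_0\sqrt{(j-i)h}.
\end{equation}
Moreover, $|S_0|\to0$ by \eqref{Initial}. By compactness in $BV$, along a subsequence $E^h(t)\to E(t)$ in $L^1$ for every $t$. The limit is continuous in $t$, and $E(0)=E_0$.

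Taking $F=E_k$ in \eqref{Crude}, we get
\begin{equation}\label{Jumps}
\mu_{E_{k+1}}(\eta)-\mu_{E_k}(\eta)\leq\lambda\|\na\eta\|_\infty|S_k|\qquad\text{for }0\leq\eta\in C_c^1(\R^n),\ k\geq0.
\end{equation}
Hence the functions $t\mapsto\mu_t^h(\eta)$ have uniformly bounded variation on bounded intervals. Apply Helly's theorem to a countable dense family of $\eta$. Along a further subsequence, $\mu_t^h\overset*\rightharpoonup\mu_t$ for every $t$. Lower semicontinuity gives $\mu_{E(t)}\leq\mu_t$. At $t=0$ the total masses agree by \eqref{Initial}, so $\mu_0=\mu_{E_0}$. This proves Definition \ref{Def}(1).

\subsubsection{Proof that the limit is an integral varifold}

Fix $T>0$ and $0<s\leq1$. For small $h$, we sum \eqref{TubeIneq} over $1\leq k\leq T/h$. The integrals of $q_s$ telescope, and $\int q_s(\rho_{E_1})\leq s^2|B_{R_0+\lambda}|$. Therefore
\[
\int_h^T\big|\{\rho_{E^h(t)}<s\}\big|\ud t\leq\Lambda_Ts,
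\]
where $\Lambda_T$ is independent of $h$ and $s$. Put $m_s(t):=\liminf_{h\to0}|\{\rho_{E^h(t)}<s\}|$. Two applications of Fatou's lemma give
\[
\int_0^T\liminf_{j\to\infty}\,j\,m_{1/j}(t)\ud t\leq\Lambda_T.
\]
Every point of $\spt\mu_t$ is a limit of points of $\pa E^h(t)$. By Fatou's lemma in $x$,
\[
\big|(\spt\mu_t)^{s/\lambda}\big|\leq m_s(t).
\]
So $\spt\mu_t$ has finite lower Minkowski content for a.e.\ $t$. Covering by a maximal separated family of balls, we conclude that
\begin{equation}\label{Finite}
\HH(\spt\mu_t)<\infty\qquad\text{for a.e. }t.
\end{equation}

For a.e.\ $t>0$, we have both \eqref{Finite} and $\liminf_{h\to0}\int|H^h|^2\ud\|V_t^h\|<\infty$. Fix such a $t$. Take any subsequence along which these integrals are bounded and $V_t^h$ converges to some varifold $V$. The projection of $\phi(\nu)V$ onto $\R^n$ is $\mu_t$, so $\spt\|V\|=\spt\mu_t$. By \eqref{DiscreteEL} and Proposition \ref{Compact}, $V$ is integral. The rectifiable measure $\mu_t$ determines its tangent planes, and hence determines $V$ in a Borel way. We call this varifold $V_t$. It does not depend on the subsequence.

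By \eqref{Uniform}, the times at which $\int|H^h|^2\ud\|V_t^h\|>M$ have measure at most $CP_0/M$. It follows that $V_t^h(g)\to V_t(g)$ in measure on bounded time intervals, for each continuous $g$. Consequently,
\[
\bV^h:=V_t^h\otimes\mathrm dt\ \overset*\rightharpoonup\ \bV:=V_t\otimes\mathrm dt.
\]
By \eqref{Uniform}, along a subsequence $H^h\bV^h\overset*\rightharpoonup H\bV$ with $H\in L^2(\bV)$. Since $\bV$ is concentrated on a graph over $(x,t)$, the field $H$ is a function of $(x,t)$. The equation \eqref{DiscreteEL} passes to the limit for a.e.\ $t$. Testing with $(\mathbf I-\nu\otimes\nu)X$ shows that $H$ is parallel to $\nu$. This proves Definition \ref{Def}(2).

\subsubsection{Showing that the limit is a weak solution}

\begin{proof}[Proof of \eqref{Brakke}]
By approximation, we may assume that $\eta$ is smooth. Fix $T>t_2+1$ and $\delta\in(0,\delta_0]$, and let $C_\delta$ be as in Proposition \ref{Sharp}.

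Approximate $\nu\otimes\nu$ in $L^2(\|\bV\|)$ by a continuous matrix field. In this way we find a space-time grid whose faces are $\|\bV\|$-null, and a unit vector $e(x,t)$ that is constant on each cell, such that
\[
\int_0^T\!\!\int\big(1-(\nu\cdot e)^2\big)\ud V_t\ud t\leq\frac{\delta}{2C_\delta}.
\]
For $1\leq k\leq t_2/h$, apply Proposition \ref{Sharp} to $E_k$ with the field $e(\cdot,kh)$. Let $b_k$ and $\zeta_k$ be the resulting quantities. We have $e(\cdot,t)=e(\cdot,kh)$ on $[kh,(k+2)h)$, except for a number of indices $k$ that is bounded independently of $h$. Also, $\bV^h\overset*\rightharpoonup\bV$, the faces are null, and $h\ell^{-1}\sum_k|S_k|\to0$ by \eqref{Holder}. Hence
\begin{equation}\label{Sumb}
\limsup_{h\to0}\,C_\delta\sum_khb_k\leq\delta.
\end{equation}

Put $\eta_k=\eta(\cdot,kh)$. Then
\[
\mu_{E_{k+1}}(\eta_{k+1})-\mu_{E_k}(\eta_k)=(\mu_{E_{k+1}}-\mu_{E_k})(\eta_{k+1})+\int_{kh}^{(k+1)h}\mu_t^h(\pa_t\eta)\ud t.
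\]
We estimate the first term on the right by \eqref{SharpIneq} if $k\geq1$, and by \eqref{Jumps} if $k=0$. For any continuous vector field $X(x,t)$, we have $-v_k^2\leq|X|^2-2H^h\cdot X$. Set
\[
G(\xi):=\psi(\nu)\big(\eta|X|^2-2\eta\,\xi\cdot X+(\xi\cdot\nu)D\phi(\nu)\cdot\na\eta\big),
\]
which is affine in $\xi$. The first term on the right of \eqref{SharpIneq} is then at most the integral of $\zeta_kG(H^h)$ over the corresponding time step, up to an error from freezing the time in $\eta$. By \eqref{Uniform}, these errors have total size $O(h)$. By \eqref{Sumb}, \eqref{Uniform}, and the Cauchy--Schwarz inequality, replacing $\zeta_k$ by $1$ costs $O(\sqrt\delta)$ in the limit.

Sum over $\lfloor t_1/h\rfloor\leq k<\lfloor t_2/h\rfloor$ and let $h\to0$. We obtain
\[
\mu_t(\eta(\cdot,t))\Big|_{t_1}^{t_2}\leq\int_{t_1}^{t_2}\!\!\int\big(G(H)+\phi(\nu)\pa_t\eta\big)\ud\|V_t\|\ud t+O(\sqrt\delta),
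\]
where the implied constant depends on $\eta,X,T,P_0$ but not on $\delta$. Let $\delta\to0$, and then let $X\to H$ in $L^2(\|\bV\|)$ on $(0,T)$. This gives \eqref{Brakke}.
\end{proof}

\begin{proof}[Proof of \eqref{Transport}]
We adapt an argument from \cite{MR08,ST24}. Put $\bmu:=\mu_t\otimes\mathrm dt$, and let $\chi(x,t):=\chi_{E(t)}(x)$. Let $O\Subset\R^n\times(0,\infty)$ be open, and let $g\in C_c^1(O)$ with $|g|\leq1$. Then
\[
\Big|\iint\chi_{E^h(t)}\,\pa_tg\ud x\ud t\Big|\leq\sum_k\big|S_k\cap\spt g(\cdot,(k+1)h)\big|.
\]
Apply \eqref{Volume} and let $h\to0$. This gives
\[
|\pa_t\chi|(O)\leq CM\bmu(O)+P_0/M\qquad\text{for every }M>0.
\]
Thus $\pa_t\chi$ is a measure and $|\pa_t\chi|\ll\bmu$. Also $|\na\chi|\leq\lambda\bmu$. So $\{\chi=1\}$ has locally finite perimeter in space-time, and $|D\chi|\ll\bmu$. In particular, the density of $\bmu$ with respect to $|D\chi|$ is positive $|D\chi|$-a.e.

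Let $\mathbf b:=\psi(\nu)(H\cdot\nu)D\phi(\nu)/\phi(\nu)$. By \eqref{Brakke}, the distribution $\pa_t\bmu+\dv(\mathbf b\bmu)$ is nonpositive, so it is a Radon measure. Apply Lemma \ref{Tangent} to $(\mathbf b,1)\bmu$ and the reduced boundary of $\{\chi=1\}$. It shows that $(\mathbf b,1)$ is tangent to this boundary $|D\chi|$-a.e. This means that
\[
\pa_t\chi=-\mathbf b\cdot\na\chi=(\mathbf b\cdot\nu_{E(t)})\,(\HH\res\pa^*E(t))\otimes\mathrm dt.
\]
Since $\mu_{E(t)}\leq\mu_t$, we have $\nu=\pm\nu_{E(t)}$ a.e.\ on $\pa^*E(t)$. Hence $\mathbf b\cdot\nu_{E(t)}=\psi(\nu_{E(t)})H\cdot\nu_{E(t)}$, which is \eqref{Transport}.
\end{proof}

This completes the proof of Theorem \ref{ThmI}.

\subsection{The generic case: proof of Theorem \ref{ThmII}}

\subsubsection{Construction of approximating solutions}

After multiplying $u_0$ by a positive constant, we may assume that it is $1$-Lipschitz with respect to $\psi^\circ$. Let $\mathcal A$ be the set of $a\in(a_-,a_+)$ for which $\{u_0<a\}$ has finite perimeter and $|\{u_0=a\}|=0$. It has full measure. For $a\in\mathcal A$, let $E_k^a$ be the iterates of the scheme and let $S_k^a=E_k^a\sd E_{k+1}^a$. We claim that for $a<b$ in $\mathcal A$,
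\begin{equation}\label{Nested}
E_k^a+\xi\subset E_k^b\qquad\text{whenever }\psi^\circ(\xi)<b-a.
\end{equation}
This is clear for $k=0$. Assume it for $k$, and assume $E_k^a\neq\emptyset$, since otherwise there is nothing to prove. Then $d_{E_k^b}\leq d_{E_k^a}-(b-a)$, and therefore $d_{E_k^b}<d_{E_k^a}(\cdot-\xi)$. Proposition \ref{Basic}(d) gives \eqref{Nested} for $k+1$.

Define
\[
u_k(x):=\inf\big(\{a\in\mathcal A:x\in E_k^a\}\cup\{a_+\}\big),\qquad u^h(t):=u_k\ \text{ for }kh\leq t<(k+1)h.
\]
By \eqref{Nested}, $u_k$ is $1$-Lipschitz with respect to $\psi^\circ$, and $\{u_k<a\}\subset E_k^a\subset\{u_k\leq a\}$. It equals $a_+$ outside a fixed ball. Let $\mathcal L$ be the class of Lipschitz functions that equal $a_+$ outside some ball, and put $\Phi(u):=\int\phi(\na u)\ud x$ for $u\in\mathcal L$. By the coarea formula,
\[
\Phi(u_k)=\int_{a_-}^{a_+}P_\phi(E_k^a)\ud a\leq\Phi(u_0).
\]

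\subsubsection{Uniform estimates and convergence of $u^h$}

Let $\Lambda:=|\dv z|(\R^n)$, with $z$ as in \eqref{Admissible}. The truncation in the next proof is the one used for completely accretive operators in \cite{BC91}.

\begin{lem}\label{Stable}
For all $k\geq0$ and $u\in\mathcal L$,
\begin{equation}\label{StableIneq}
\Phi(u_k)\leq\Phi(u)+\Lambda\|u-u_k\|_\infty.
\end{equation}
\end{lem}

\begin{proof}
For $k=0$, condition \eqref{Admissible} gives
\[
\Phi(u_0)=\int z\cdot\na u\ud x+\int z\cdot\na(u_0-u)\ud x\leq\Phi(u)+\Lambda\|u-u_0\|_\infty.
\]
Assume \eqref{StableIneq} for $k$. Let $u\in\mathcal L$ and $s:=\|u-u_{k+1}\|_\infty$. With $\Theta(r):=\operatorname{sign}(r)(|r|-s)_+$, define
\[
\hat u:=u_k+\Theta(u-u_k),\qquad\check u:=u-\Theta(u-u_k).
\]
Both functions belong to $\mathcal L$. Almost everywhere, the pair $(\na\hat u,\na\check u)$ is a permutation of $(\na u,\na u_k)$. Hence
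\[
\Phi(\hat u)+\Phi(\check u)=\Phi(u)+\Phi(u_k).
\]
Since $|\check u-u_k|\leq s$, the induction hypothesis gives $\Phi(u_k)\leq\Phi(\check u)+\Lambda s$. Thus $\Phi(\hat u)\leq\Phi(u)+\Lambda s$.

Because $|u-u_{k+1}|\leq s$, the value $\hat u(x)$ lies between $u_k(x)$ and $u_{k+1}(x)$ for every $x$. So $\{\hat u<a\}\sd E_{k+1}^a\subset S_k^a$ for a.e.\ $a$. By \eqref{Between} and the coarea formula, $\Phi(u_{k+1})\leq\Phi(\hat u)$. This proves \eqref{StableIneq} for $k+1$.
\end{proof}

We have $\|u_{k+1}-u_k\|_{L^1}=\int|S_k^a|\ud a$. Integrating \eqref{Holder} in $a$ gives
\[
\|u_j-u_i\|_{L^1}\leq C\Phi(u_0)\sqrt{(j-i)h}\qquad\text{for }1\leq i<j.
\]
Moreover, $S_0^a\subset\{|u_0-a|\leq C_0\ell\}$ lies in a fixed ball, so $\|u_1-u_0\|_{L^1}\to0$. Together with the Lipschitz bound, these estimates give a subsequence such that, for every $t$, the functions $u^h(t)$ converge uniformly to some $u(t)\in\mathcal L$. Take $u=u(t)$ in Lemma \ref{Stable} and use lower semicontinuity. We obtain
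\begin{equation}\label{Strict}
\Phi(u^h(t))\to\Phi(u(t))\qquad\text{for every }t\geq0.
\end{equation}

\subsubsection{Showing that almost every level set has unit density}

Fix $t$. For a.e.\ $a$, the sets $E^{a,h}(t)$ converge in $L^1$ to $\{u(t)<a\}$. For these $a$,
\[
\liminf_{h\to0}P_\phi(E^{a,h}(t))\geq P_\phi(\{u(t)<a\}).
\]
By \eqref{Strict}, the integrals in $a$ of the perimeters converge. Hence the perimeters converge in $L^1(a_-,a_+)$. By dominated convergence, they converge in $L^1((a_-,a_+)\times(0,T))$ for every $T$.

Pass to a subsequence along which they converge for a.e.\ $(a,t)$. For a.e.\ $a\in\mathcal A$, both the sets and their perimeters then converge for a.e.\ $t$. By \eqref{Holder} and $|S_0^a|\to0$, the sets converge for every $t$ to a limit $E^a(t)$. The perimeters are bounded by $P_\phi(E_0^a)$, so they converge in $L^1(0,T)$.

Fix such an $a$. Since $|\pa E_0^a|=0$, Theorem \ref{ThmI} provides measures $\mu_t$ that form a weak solution together with $E^a(t)$. For a.e.\ $t$, we have $\mu_{E^a(t)}\leq\mu_t$ and $\mu_t(\R^n)=P_\phi(E^a(t))$. Hence $\mu_t=\mu_{E^a(t)}$. This completes the proof of Theorem \ref{ThmII}.

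\appendix

\section{Auxiliary geometric facts}

\subsection{Measures with bounded divergence}

\begin{lem}\label{Tangent}
Let $\mathbf m$ be an $\R^N$-valued Radon measure on an open subset of $\R^N$ such that $\dv\mathbf m$ is a Radon measure. Let $\Sigma$ be an $(N-1)$-rectifiable set of locally finite measure. Then the density $\mathbf a$ of $\mathbf m$ with respect to $\mathcal H^{N-1}\res\Sigma$ is tangent to $\Sigma$ at $\mathcal H^{N-1}$-a.e.\ point.
\end{lem}

\begin{proof}
By differentiation of measures, the following holds at a.e.\ $x\in\Sigma$. The blow-ups of $\mathbf m$, normalized by $r^{1-N}$, converge to $\mathbf a(x)\,\mathcal H^{N-1}\res T_x\Sigma$, and $|\dv\mathbf m|(B_r(x))=O(r^{N-1})$. The divergences of the blow-ups therefore have mass $O(r)$ on compact sets. So the limit is divergence free, which forces $\mathbf a(x)\in T_x\Sigma$.
\end{proof}

We also need the following consequence of \cite[Proposition 3.1]{ADHR19}.

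\begin{thm}[\cite{ADHR19}]\label{ADHR}
Let $\mathbf M$ be a matrix-valued Radon measure on $\R^n$ whose row-wise divergence is a Radon measure. Assume that, at $|\mathbf M|$-a.e.\ $x$, the matrix $\frac{\mathrm d\mathbf M}{\mathrm d|\mathbf M|}(x)$ has rank at least $n-1$ and $\limsup_{r\to0}r^{1-n}|\mathbf M|(B_r(x))>0$. Then $|\mathbf M|\ll\HH\res\Sigma$ for some $(n-1)$-rectifiable set $\Sigma$.
\end{thm}

\subsection{Limits of integral varifolds}

The next statement combines known arguments of Allard \cite{All86}, De Philippis--De Rosa--Ghiraldin \cite{DDG18}, and De Rosa \cite{DR18}. We prove the version that we use.

\begin{prop}\label{Compact}
Let $V_j$ be integral varifolds supported in a fixed ball, with $V_j\overset*\rightharpoonup V$ and $\sup_j|\delta_\phi V_j|(\R^n)<\infty$. If $\HH(\spt\|V\|)<\infty$, then $V$ is integral.
\end{prop}

\begin{proof}
\emph{Step 1. Rectifiability.} Write $V=\|V\|\otimes\sigma_x$ and put $A(x):=\int\bT(\nu)\ud\sigma_x(\nu)$. The measure $\mathbf M:=A\|V\|$ has divergence $-\delta_\phi V$, which is a finite measure. Its total variation is comparable to $\|V\|$, since $\operatorname{tr}\bT=(n-1)\phi$.

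If $A(x)\xi=0$ with $|\xi|=1$, then
\[
0=D\phi(\xi)\cdot A(x)\xi=\int\big\{\phi(\nu)\phi(\xi)-(D\phi(\xi)\cdot\nu)(D\phi(\nu)\cdot\xi)\big\}\ud\sigma_x(\nu).
\]
By strict convexity, the integrand is positive unless $\nu=\pm\xi$. Hence $\sigma_x$ is the Dirac mass at $\pm\xi$. In particular, $A(x)$ has rank at least $n-1$.

Since $\HH(\spt\|V\|)<\infty$, the points where the upper $(n-1)$-density of $\|V\|$ vanishes form a $\|V\|$-null set. By Theorem \ref{ADHR}, $\|V\|=\theta\,\HH\res\Sigma$ for a rectifiable set $\Sigma\subset\spt\|V\|$. Lemma \ref{Tangent}, applied to each row of $\mathbf M$, gives $A\nu_\Sigma=0$. Thus $\sigma_x$ is the Dirac mass at $\pm\nu_\Sigma(x)$ for $\|V\|$-a.e.\ $x$.

\emph{Step 2. Integrality.} We may assume that $|\delta_\phi V_j|\overset*\rightharpoonup\gamma$. At $\|V\|$-a.e.\ $x$, the varifold $V$ has a tangent plane with multiplicity $\theta=\theta(x)$, and $\gamma(B_r(x))=O(r^{n-1})$. Rescaling about $x$ and taking a diagonal sequence, we find integral varifolds $W_j$ that converge to $\theta$ times a hyperplane and have locally uniformly bounded first variation. Choose coordinates $(y,x_n)$ in which the hyperplane is $\{x_n=0\}$, and let $\pi(y,x_n)=y$.

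Let $\varphi=\varphi_1(y)\varphi_2(x_n)$ be a smooth cut-off with values in $[0,1]$, equal to $1$ on $\{|y|\leq1,\ |x_n|\leq1\}$. By the area formula,
\[
\pi_\#\big(\varphi|\nu_n|\,\|W_j\|\big)=N_j\ud y
\]
for functions $N_j\in L^1(\R^{n-1})$. They converge to $\theta\varphi_1$ in the sense of measures. On the unit disc, $N_j$ differs from an integer-valued function by a term that tends to zero in $L^1$.

Test $\delta_\phi W_j$ with $\varphi\,g(y)\,e_i$ for $i<n$. We have $\bT_{im}(\pm e_n)=\phi(e_n)\delta_{im}$ for $i<n$, and $\nu\to\pm e_n$ in the varifold sense. It follows that
\[
\na N_j=\dv\mathbf A_j+\mathbf b_j,
\]
where the measures $\mathbf A_j$ and $\mathbf b_j$ are supported in a fixed compact set, $|\mathbf A_j|(\R^{n-1})\to0$, and $\sup_j|\mathbf b_j|(\R^{n-1})<\infty$. If $\mathcal N$ is the fundamental solution of the Laplacian in $\R^{n-1}$, then
\[
N_j=D^2\mathcal N*\mathbf A_j+\na\mathcal N*\mathbf b_j.
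\]
The second term is precompact in $L^1_{\rm loc}$. The first term is then a locally integrable function, and it tends to zero in distributions. It also tends to zero in measure, by the weak $(1,1)$ estimate for singular integrals applied to mollifications of $\mathbf A_j$. Thus the second term converges to $\theta\varphi_1$ in $L^1_{\rm loc}$, and $N_j\to\theta$ in measure on the unit disc. Therefore $\theta$ is an integer.
\end{proof}

\end{document}
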